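\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\def\part#1{\medbreak\noindent{\bf #1.}\par\nobreak}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\def\bz{\mathbb Z}
\def\bq{\mathbb Q}
\def\bc{\mathbb C}
\def\bh{\mathbb H}
\def\id{\mathrm{id}}
\def\Wh{\mathrm{Wh}}
\def\nat{\mathbin{\natural}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Lefschetz fibrations in cohomotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed oriented manifold of even dimension at least eight, every map to the $2$-sphere that is nonzero on second rational cohomology is homotopic to a Lefschetz fibration, and every two-dimensional cohomology class of infinite order is dual to the fibers of a Lefschetz pencil. Nothing is assumed about the fundamental group or the tangent bundle. The proofs combine surgery and pseudo-isotopy theory with a triangularization theorem for matrices over group rings.
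\end{abstract}

\maketitle
\parskip 4pt

Throughout, $M$ is a smooth, closed, connected, oriented manifold of dimension $2n\ge8$, and $\pi^2(M)=[M,S^2]$ is its second cohomotopy set. An element $u\in\pi^2(M)$ determines a class $\alpha(u)=u^*[S^2]\in H^2(M;\bz)$, dual to the regular fibers. A generic map in the class $u$ is a {\it Morse $2$-function}, singular along circles of folds and cusps. We show that when $\alpha(u)$ has infinite order these circles can be removed altogether, in exchange for finitely many singular points of the simplest kind.

By a {\it Lefschetz fibration} we mean a smooth map to an oriented surface that has the form $z_1^2+\dots+z_n^2$ in suitable complex coordinates near each critical point, the coordinate on the surface being orientation preserving. The critical point is {\it positive} or {\it negative} according to whether $z_1,\dots,z_n$ give the orientation of the source or its opposite. We write $\chi$ and $\sigma$ for the Euler characteristic and the signature.

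\begin{theorem1}
If $\alpha(u)$ has infinite order, then $u\in\pi^2(M)$ contains Lefschetz fibrations with connected fibers and arbitrarily many critical points, at most one of them negative. All the critical points can be made positive if and only if $n$ is odd or
\begin{equation}
\chi(M)\equiv(-1)^{n/2}\sigma(M)\pmod4. \tag{{\bf c}}
\end{equation}
If $\alpha(u)$ has finite order, then a Lefschetz fibration in $u$ must have exactly $(-1)^n\chi(M)$ critical points.
\end{theorem1}

\noindent{\bf Remark.} It follows that $M$ has Lefschetz fibrations over $S^2$ with arbitrarily many critical points exactly when $H^2(M;\bq)$ contains a nonzero class of square zero. Indeed, a multiple of such a class is pulled back from $S^2$: the obstructions beyond the square have finite coefficient groups, and are killed by composing with a self-map of $S^2$ of suitable degree.

The question comes from dimension four, where Kirby, Melvin and Teichner \cite{KMT} enumerated $\pi^2$ with the study of Morse $2$-functions in mind. There every manifold has a Lefschetz fibration if indefinite folds are also allowed \cite{Baykur,Lekili,AK}, and Etnyre and Fuller \cite{EF} found fibrations with no folds after changing the manifold by surgery on a circle. In higher dimensions, Gay and Kirby \cite{GK} removed the definite folds from a Morse $2$-function, and Funar and Pintea \cite{FP} constructed families of manifolds that map to low-dimensional spheres with finitely many critical points. Theorem 1 is closest in spirit to the open book theorems of Winkelnkemper \cite{Wi} and Quinn \cite{Q2}. In contrast with open books, however, there is no obstruction coming from the fundamental group.

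A {\it Lefschetz pencil} on $M$ consists of a closed submanifold $B$ of codimension four and a Lefschetz fibration $M-B\to\bc P^1$ that has the local form $[z_1:z_2]$ along $B$. The closures of its regular fibers are closed oriented submanifolds of $M$.

\begin{theorem2}
Every class of infinite order in $H^2(M;\bz)$ is dual to the fibers of a Lefschetz pencil with $B\ne\emptyset$ and only positive critical points. In particular, $M$ has such a pencil whenever $b_2(M)>0$.
\end{theorem2}

Donaldson \cite{Do} constructed pencils on symplectic manifolds, for large multiples of an integral symplectic class. Gompf \cite{Go} recovered a symplectic form from a pencil whose fibers carry suitable symplectic data. Theorem 2 shows that in our dimensions the existence of the underlying smooth pencil is no obstruction at all to being symplectic.

Our arguments use the Whitney trick and pseudo-isotopy theory in the fiber, and {\it they do not reach dimensions $4$ and $6$}. In particular we do not decide which of the classes listed in \cite{KMT} contain Lefschetz fibrations. For gauge theoretic constraints in dimension $6$, see \cite{KLMM}.

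Both theorems rest on an algebraic one. Let $G$ be a group and $R=\bz[G]$, and let $A^*$ denote the conjugate transpose of a matrix $A$ for the involution $g\mapsto g^{-1}$. A {\it form} is an invertible matrix $\Theta$ over $R$, with no symmetry assumed. It is {\it congruent} to $A\Theta A^*$ whenever $A$ is invertible with trivial Whitehead torsion. It is {\it triangular} if it is congruent to a lower triangular matrix with all diagonal entries equal to $1$. For $k\ge0$ we write $\Theta^k$ for the block sum of $k$ copies of $\Theta$, and we set $\bh(T)=\smat0TI0$.

\begin{theorem3}
Suppose that $g_1,\dots,g_d\in G$ and that $g_1\cdots g_d$ is a product of $h$ commutators. Choose any $r_1,\dots,r_d\in R$, and set
$$
\Phi\ =\ \bh(C_1)\oplus\dots\oplus\bh(C_d),\qquad C_i=\mat0{-g_i}1{r_i}.
$$
There is a $q>0$, depending only on $d$ and $h$, with the following properties. The form $\Phi^q$ is triangular. For every form $\Theta$ that is trivial in $K_1(R)$, the form $\Theta\oplus\Phi^{kq}$ is triangular for some $k$. Multiplying $\Theta$ on the right by an elementary matrix changes the least such $k$ by at most $3$.
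\end{theorem3}

Here is the connection. The exterior of a suitable fiber has a Seifert form, and a triangular basis for this form is a system of Lefschetz thimbles. To find one we may add handles to the fiber. But the map need not have a section, and then a new handle is dragged around an essential loop as it travels over the base. It contributes a summand $\bh(C_i)$, with $g_i$ the class of that loop. Theorem 3 says that these twisted summands are good enough.

Stable triangularization of integral Seifert forms goes back to Neumann and Rudolph \cite{NR}, and Gaussian elimination with prescribed pivots, over a field, to Sourour \cite{So}. We also use the reversal symmetry of noncommutative continuants, familiar from Cohn \cite{Co}.

\setcounter{section}{-1}
\section{Preliminaries}

Sections 1, 2 and 3 prove the theorems with those numbers, and Section 3 is independent of the geometry. Here we introduce the pieces into which $M$ will be cut, and recall what is needed about pseudo-isotopies. Set $m=n-1\ge3$.

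\part{Schur complements}

A form is {\it built from} $\Theta_1,\dots,\Theta_k$ if it is congruent to a block lower triangular matrix with these diagonal blocks. A form built from triangular forms is triangular, and so is the inverse of a triangular form. If $\Theta=\smat abcd$ with $a$ invertible, then $\Theta$ is built from $a$ and the {\it Schur complement} $d-ca^{-1}b$. The latter is the restriction of $\Theta$ to the left or right orthogonal complement of the first block, and its inverse is the lower right corner of $\Theta^{-1}$.

\part{Blocks}

Let $P$ be a compact connected $2m$-manifold. A {\it block} with fiber $P$ is a compact oriented $2n$-manifold $E$ whose boundary is the union of $\partial P\times D^2$ and a $P$-bundle over $\partial D^2$, such that the pair $(E,P)$ is $m$-connected. The bundle is trivialized over a marked arc $J\subset\partial D^2$. The block is {\it Lefschetz} if the map $\partial E\to D^2$ extends to a Lefschetz fibration of $E$, and {\it positive} if this can be done with only positive critical points.

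The {\it sum} $E\nat E'$ is formed by attaching two blocks along their marked arcs, in order, to a trivial block $P\times D^2$. If $P$ lies in a larger $2m$-manifold, then $E$ extends by a product to a block with that larger fiber. We give the extension the same name, and say that it is {\it supported in} $P$. Sums and extensions of positive blocks are positive. Blocks with disjoint supports commute, since they can be placed side by side over the same disk.

A {\it pseudo-isotopy} of $P$ is a diffeomorphism $\psi$ of $P\times I$ that is the identity near $P\times0\cup\partial P\times I$. Cutting $P\times D^2$ along a diameter and regluing by $\psi$ gives a block $E_\psi$, which depends only on the isotopy class of $\psi$.

\part{The Seifert form}

Let $R=\bz[\pi_1P]$. The boundary of a block is the union of two pieces, each of which collapses to a fiber. By duality, the only nonzero homology module of $(E,P)$ over $R$ is therefore
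$$
A(E)\ =\ H_n(E,P;R)\ =\ \pi_n(E,P),
$$
and it is stably free with a preferred class of stable bases \cite[Ch.\ 2]{Wall}. Represent $x,y\in A(E)$ by cycles whose boundaries lie over two distinct points of $J$, in order, and let $\Theta_E(x,y)\in R$ be their equivariant intersection number.

A Lefschetz block with one critical point has $\Theta_E=(\pm1)$. We fix the overall sign of the definition so that this is the sign of the critical point. For even $n$, this multiplies the usual intersection number by $(-1)^{n/2}$.

We have $A(E\nat E')=A(E)\oplus A(E')$. One of the two pairings between the summands vanishes, and the other is, up to sign, the intersection number of the boundaries in $P$. Blocks with disjoint supports are thus orthogonal.

Poincar\'e duality is a simple equivalence \cite[Theorem 2.1]{Wall}, so in a preferred basis $\Theta_E$ is a form with trivial Whitehead torsion. Its class
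$$
\delta(E)\ \in\ \pm H_1(P)\ \subset\ K_1(R)
$$
is independent of the preferred basis, makes sense for stable bases as well, and is multiplicative under sums.

\begin{lemma}\label{thimble}
{\rm(a)} Let $e$ belong to a preferred basis of $A(E)$, with $\Theta_E(e,e)=\pm1$. Then $E=L\nat E'$, where $L$ is Lefschetz with one critical point of that sign, and $\Theta_{E'}$ is the Schur complement.

{\rm(b)} If $\Theta_E$ is triangular, then $E=L\nat E_\psi$ for a positive block $L$ and a pseudo-isotopy $\psi$.
\end{lemma}

\begin{proof}
Represent $e$ by a generic $n$-disk with boundary $\Gamma\subset P\times J$, and embed the disk by piping its double points off the boundary. The disk frames the normal bundle of $\Gamma$, so a unit normal field on $\Gamma$ is a map $S^m\to S^m$. Choose a field $\nu$ given by an orthogonal map, of the degree for which the disk meets its push-off along $\nu$ exactly $\Theta_E(e,e)$ times algebraically.

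By the compression theorem \cite{RS}, an isotopy of $\Gamma$ makes $\nu$ point in the direction of $J$. Then $\Gamma$ projects to an immersed sphere in $P$, which we take to be generic. The two sheets at each double point are ordered by $J$, so the double point has a sign and a group element. Slide the push-off along $J$ until it lies entirely beyond $\Gamma$. It crosses $\Gamma$ once for each double point, and the intersection number is $\Theta_E(e,e)$ both before and after. Hence the ordered double points sum to zero in $R$.

The double points therefore cancel in pairs by Whitney moves in $P$ in which one Whitney arc joins two upper sheets and the other joins two lower sheets. After the first arc is raised above the second, such a move lifts to an isotopy in $P\times J$. So $\Gamma$ can be moved into one fiber, with $\nu$ still pointing along $J$. A handle attached along a sphere in a fiber, with a framing in which the base direction is an orthogonal map $S^m\to S^m$, is precisely a Lefschetz handle \cite{Kas}.

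Let $L$ be a regular neighborhood of the fiber and the disk, and $E'$ its complement. Since $E$ is obtained from $E'$ by attaching an $n$-handle along a sphere in a fiber, $E'$ is a block. Its module is a one-sided orthogonal complement of $e$, and this proves (a).

For (b), repeat until $A(E')=0$ with zero torsion. By the $s$-cobordism theorem $E'$ is then $P\times I\times I$, fibered in the standard way over three sides of the square. The fibration over the fourth side differs from the standard one by a pseudo-isotopy.
\end{proof}

\part{Spun blocks}

Let $V$ be a cobordism from $P$ to $P'$ made of $s$ handles of index $m$, and let $y$ be a diffeomorphism of $V$ that fixes $P$ and $\partial P\times I$. Capping off the mapping torus of $y$ with $P\times D^2$ gives the {\it spun block} $E(y)$, with fiber $P'$. Its module is free of rank $2s$, generated by the cocores of the handles and the tracks of their cores.

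The block $E(\id)$ is $P'\times D^2$ surgered along the belt spheres of $V$. Adding it to another block therefore amounts to surgery on those framed spheres, pushed into the interior. In particular $E(\id)$ commutes with every block.

Now choose $s$ disjoint balls in $P$. Let $\phi_s:P\times I\to I$ be the height function with a standard cancelling pair of critical points, of indices $m$ and $m+1$, introduced over each ball. Its middle level $P'=P\,\#\,s(S^m\times S^m)$ splits $P\times I$ as $V_-\cup V_+$, and both halves are cobordisms from $P$ to $P'$ of the kind just considered. We write $E_\pm(y)$ for the corresponding spun blocks. In each summand $S^m\times S^m$, the belt spheres $a$ of $V_-$ and $b$ of $V_+$ are the two factors.

Take $s=1$, and let $\gamma$ be a {\it framed loop} in $P$ based at the ball, that is, a loop in the oriented frame bundle. Let $y_\gamma$ push the ball around $\gamma$, carrying the handle of $V_+$ with it. Define
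$$
Z_\gamma\ =\ E_-(\id)\nat E_+(y_\gamma).
$$
For the constant loop we write $Z$. This block is supported in $Q=S^m\times S^m-\mathrm{int}\,D^{2m}$, and adding it means doing surgery on $a$ and $b$. We write $Z^k$ for a sum of $k$ copies with disjoint supports.

\begin{lemma}\label{Zform}
The Seifert form of $Z_\gamma$ is congruent to $\bh(C)$, where $C=\smat0{-g}1r$ and $g=\gamma^{\pm1}$, the exponent depending only on conventions. Thus $\delta(Z_\gamma)=g$. Furthermore $Z=N\nat N'$, where $N$ is Lefschetz with a single, negative, critical point.
\end{lemma}

\begin{proof}
We may work in a support whose fundamental group is the infinite cyclic group $\langle\gamma\rangle$, so that all bases are preferred. Let $x_\pm$ be the cocores. Let $k_+$ and $k_-$ be the cylinders swept out by $a$ in $E_+(y_\gamma)$ and by $b$ in $E_-(\id)$ in one turn around the base. Up to units,
$$
\partial x_+=b,\qquad\partial k_+=(\gamma-1)a,\qquad\partial x_-=a,\qquad\partial k_-=0.
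$$
Each of the four cycles has a disjoint parallel copy. The disk $x_+$ meets $k_+$ once, near one end of the cylinder or the other according to the order of the arguments. So $\Theta(x_+,k_+)$ and $\Theta(k_+,x_+)^*$ lie in $\pm\langle\gamma\rangle$ and have ratio $\pm\gamma^{\pm1}$. The same holds for $x_-,k_-$ with ratio $\pm1$. The only nonzero pairing between the two summands is one of $\Theta(x_+,x_-)$ and $\Theta(x_-,x_+)$, which equals $\pm1$.

Hence the four classes form a basis, and $\Theta$ vanishes on the spans of $\{k_+,x_-\}$ and of $\{x_+,k_-\}$. It is thus congruent to $\bh(C)$ for a triangular $2\times2$ matrix $C$ whose three nonzero entries lie in $\pm\langle\gamma\rangle$, with determinant $\pm\gamma^{\pm1}$. The sign is $+$, because for $\gamma=1$ the two summands are isomorphic. Such a $C$ is conjugate to its companion matrix. Finally, $\Theta(e,e)=-1$ for one of $e=x_-\pm x_+$, and Lemma \ref{thimble}(a) gives the last assertion.
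\end{proof}

\part{Pseudo-isotopies}

We use the following facts about pseudo-isotopies $\psi$ of $P$, where $\dim P=2m\ge6$.
\begin{enumerate}
\item[(P1)] If $P$ is simply connected, then $\psi$ is isotopic to the identity \cite{Cerf}.
\item[(P2)] There is a path of functions from $\phi_0$ to $\phi_0\psi$ consisting of $s$ independent births of indices $m$ and $m+1$, then a path of Morse functions with all points of index $m$ below those of index $m+1$, and then $s$ independent deaths. There is a natural homomorphism $\Sigma$ from isotopy classes of pseudo-isotopies to $\Wh_2(\pi_1P)$, and one can take $s=1$ if $\Sigma(\psi)=0$ \cite[Part I, Chs.\ V and VI]{HW}.
\item[(P3)] The groups $\Wh$ and $\Wh_2$ of a free group vanish \cite{Wd}.
\item[(P4)] After an isotopy, $\psi$ is the identity over any given handlebody in $P$ whose handles have index at most $2m-3$ \cite{Hudson}.
\end{enumerate}

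\section{Construction of Lefschetz fibrations}

We first show that a block with $\delta=1$ becomes positive when copies of $Z$ are added to it. We then find those copies of $Z$ inside $M$.

\part{Stably positive blocks}

Suppose that $\partial P\ne\emptyset$. Let $E^{(k)}=E\nat Z^k$, where $P$ has been enlarged by boundary connected sum with $k$ copies of $Q$ along a chosen boundary component. Let $q$ be the integer given by Theorem 3 for $\Phi=\Theta_Z$, with $d=1$ and $h=0$. Call $E$ {\it stably positive} if $E^{(kq)}$ is positive for some $k$.

The block $Z^q$ is positive, by Lemma \ref{thimble}(b) and (P1), so $k$ can always be increased. Sums of stably positive blocks are stably positive. The same goes for extensions from a neighborhood of an $m$-complex, since the copies of $Q$ can be slid through the complement of the support to $\partial P$.

\begin{proposition}\label{stable}
If $\partial P\ne\emptyset$ and $\delta(E)=1$, then $E$ is stably positive. Moreover there is a $k_0$, depending only on $n$, such that $E_\psi^{(k_0)}$ is positive whenever $\Sigma(\psi)=0$.
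\end{proposition}

\begin{proof}
{\it Step 1: reduction to pseudo-isotopies.} After stabilizing, $A(E)$ has a preferred basis. Theorem 3 and Lemma \ref{thimble}(b) then give
\begin{equation}
E^{(kq)}\ =\ L\nat E_\psi\qquad\text{with $L$ positive.}\tag{{\bf s}}
\end{equation}
By (P1), this proves the first assertion when $P$ is simply connected. In particular every $Z^r$ is stably positive, so a block is stably positive as soon as one of its stabilizations is. It remains to treat the blocks $E_\psi$.

{\it Step 2: a stabilization of $E_\psi$ is a sum of two spun blocks.} Place the balls that define $\phi_s$ in a collar of $\partial P$, where $\psi$ is the identity. By (P2) and the uniqueness of births \cite{Cerf}, there is a path of Morse functions $f_t$ from $\phi_s$ to $\phi_s\psi$ whose middle levels separate the two indices. Let $h_t$ be an isotopy of $P\times I$, fixed on the boundary, that carries $P'$ to the middle level of $f_t$. Then $\psi'=\psi h_1$ preserves $V_-$ and $V_+$.

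Picture the base of $Z^s=E_-(\id)\nat E_+(\id)$ as two disks, one above the other. Over the vertical line through their centers lies $V_-\cup V_-\cup V_+\cup V_+$, and the two middle pieces form $P\times I$. Cut along this hypersurface and reglue by the identity on the bottom piece, by $\psi$ in the middle, and by $\psi_1\times\id$ on the top piece, where $\psi_1=\psi|_{P\times1}$. Since $\psi$ is supported away from the balls, the result is $E_\psi^{(s)}$. We may use $\psi'$ in place of $\psi$, and then the gluing respects the two summands. Thus
$$
E_\psi^{(s)}\ \cong\ E_-(y_-)\nat E_+(y_+),\qquad y_-=\psi'|_{V_-},\quad y_+=(\psi_1\times\id)^{-1}\psi'|_{V_+}.
$$

The functions $f_th_t$ define fiberwise Morse functions on the mapping tori of $y_\pm$. So each mapping torus is described by a loop of attachments of $s$ handles of index $m$ to $P$. The spun block is a product over the part of $P$ that the attaching spheres never visit.

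{\it Step 3: the case $\Sigma(\psi)=0$.} Take $s=1$. We can precede the path $f_t$ by one that carries the ball around a loop and rotates it. So we may assume that the lower critical point traces a null-homotopic loop, and that its descending disk returns with its original orientation. The equivariant incidence number of the two handles is constant along the path, so the same is true of the upper point and its ascending disk. These disks show that each of the two loops of attaching spheres is null-homotopic as a loop of maps $S^{m-1}\to P$.

A generic null-homotopy consists of embeddings, apart from finitely many immersions with one double point. Hence the loop of embedded spheres can be deformed to a product of loops of the following kind: a ball meets the sphere in two disks $\Delta$ and $\Delta'$, and $\Delta$ travels once around $\Delta'$, which stays fixed. The balls are neighborhoods of arcs and can be made disjoint. Delete from each ball a tubular neighborhood of $\Delta'$, leaving $S^m\times D^m$, and add a much thinner tubular neighborhood of the whole sphere. The resulting region contains the loop, and is a regular neighborhood of $S^{m-1}\vee S^m\vee\dots\vee S^m$. Therefore each of $E_\pm(y_\pm)$ has a simply connected support.

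Over that support its Seifert form is an integer matrix $\smat0{\pm1}{\pm1}t$, since the cocore is an isotropic basis element. The two determinants are equal, as their product is $\delta(Z)=1$. If they are $-1$, stabilize once more, write the new $Z$ as $N\nat N'$, and add $N$ to the first block and $N'$ to the second. In either case we have two blocks with $\delta=1$ and simply connected supports, and Step 1 applies to both. Each of their forms is one of finitely many matrices times a single elementary matrix. The last assertion of Theorem 3 thus bounds the number of stabilizations independently of $P$ and $\psi$. This gives $k_0$.

{\it Step 4: the general case.} A loop of handle attachments can be deformed to a sequence of isotopies and handle slides. Each slide takes place near two spheres joined by an arc, and each isotopy sweeps out cylinders $S^{m-1}\times I$. In general position these simply connected pieces meet only where one move passes to the next, and in finitely many double points. By van Kampen's theorem, a regular neighborhood of their union has free fundamental group.

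So both $E_\pm(y_\pm)$ are supported near $m$-complexes with free fundamental groups. Make these two complexes transverse, and add arcs so that the union is connected and carries $\pi_1P'$. A regular neighborhood $U$ of the union again has free fundamental group, and it supports $E_\psi^{(s)}$.

Computed over $U$, the invariant $\delta$ of this block lies in the kernel of $H_1(U)\to H_1(P')$. As $\pi_1U\to\pi_1P'$ is onto, there is a loop $\gamma$ in $U$, null-homotopic in $P'$, such that adding $Z_\gamma$ makes $\delta$ equal to $1$ over $U$. With a suitable framing of $\gamma$ we have $Z_\gamma\cong Z$ over the whole fiber, so the sum is $E_\psi^{(s+1)}$. Now apply ({\bf s}) over $U$. The pseudo-isotopy that remains has $\Sigma=0$ by (P3), and Step 3 finishes the proof.
\end{proof}

\part{The exterior of a fiber}

Let $F$ be a regular fiber of a map in the class $u$, and let $W=M-F\times\mathrm{int}\,D^2$. Call $F$ {\it taut} if $(W,F)$ is $m$-connected. Then $F$ is connected and $W$ is a block. We write $z\in\pi_1W=\pi_1F$ for the class of the meridian $\mathrm{pt}\times\partial D^2$. Taut fibers come from the usual ambient surgery below the middle dimension (compare \cite{Q1}).

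\begin{lemma}\label{taut}
If $\alpha(u)\ne0$, then $u$ has a taut fiber.
\end{lemma}

\begin{proof}
As $F$ is nonempty, $(W,F)$ is $0$-connected. Suppose it is $(j-1)$-connected, with $j\le m$. Choose finitely many disjoint embedded $j$-disks in $(W,F)$ whose union with $F$ maps to $W$ by a $j$-connected map. The meridional direction along their boundaries extends to a normal field, since $\pi_{j-1}(S^{2n-j-1})=0$. So the disks thicken to the handles of a cooriented hypersurface $Y\subset M$, a cobordism from $F$ to a new fiber $F'$ in the same class $u$.

Let $W'$ and $W_0$ be the exteriors of $F'$ and $Y$. Then $W$ is $W_0$ with handles of index $2n-j\ge j+2$ attached, so the push-off $Y\to W_0$ is $j$-connected. Also, $Y$ is $F'\times I$ with handles of index $2n-1-j\ge j+1$ attached, and $W'$ is $W_0$ with handles of index $j+1$ attached. So the composite $F'\to Y\to W_0\to W'$ is $j$-connected.
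\end{proof}

\begin{lemma}\label{handles}
Let $F$ be taut. There are a ball $O\subset F$, a framed loop $\gamma$ based at $O$ and representing $z^{\pm1}$, and a block $W^\circ$ with fiber $F-\mathrm{int}\,O$ and $\delta(W^\circ)=\delta(W)$, with the following property. Let $\gamma_1,\dots,\gamma_k$ be disjoint framed loops homotopic to $\gamma$, based at disjoint balls in $O$. Then $u$ has a taut fiber $F\,\#\,k(S^m\times S^m)$ with exterior
$$
W^\circ\nat Z_{\gamma_1}\nat\cdots\nat Z_{\gamma_k}.
$$
\end{lemma}

\begin{proof}
Since $\pi_1F\to\pi_1W$ is onto, some section of $\partial W=F\times S^1\to S^1$ bounds an embedded disk in $W$. Thicken this disk to $O\times D^2$, and remove it to get $W^\circ$. The part of $O\times D^2$ in $\partial W$ is a loop of balls in $F$. Let $\gamma$ be the inverse loop.

Insert a collar $(F\times I)\times S^1$ between $F\times D^2$ and $W$, and use $\phi_k$ in place of the height function as the latitude on $S^2$. This changes the map by a homotopy. The two hemispheres now have preimages $E_-(\id)$ and $(V_+\times S^1)\cup W$, and the exterior of a fiber over the equator is their sum.

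In the second hemisphere the handles of $V_+$ sit in a constant ball. Write $W=W\nat(F\times D^2)$, and deform the constant loop so that the ball follows $\gamma^{-1}$ around the first summand and $\gamma$ around the second. Over the first summand the handles then lie in the product $O\times D^2$. So this hemisphere is $W^\circ\nat E_+(y)$, where $y$ pushes all of $O$ around $\gamma$. Since $\dim F\ge3$, that push can be deformed into separate pushes of the $k$ small balls around the loops $\gamma_i$.
\end{proof}

\begin{lemma}\label{delta}
If $F$ is taut, then $\delta(W)=\pm z^t$ for some $t$. The sign is $+$ if and only if $n$ is odd or {\rm({\bf c})} holds.
\end{lemma}

\begin{proof}
Adding a handle multiplies $\delta$ by $z^{\pm1}$, so we may assume that $A(W)$ has a preferred basis, of rank $r$ say. Write $\delta(W)=\varepsilon g$ with $\varepsilon=\pm1$. Let $\rho:\pi_1M\to U(1)$ be a character, and use complex coefficients twisted by $\rho$. The Seifert form on $A_\rho=H_n(W,F)$ then has determinant $\varepsilon\rho(g)$.

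Let $K\subset A_\rho$ be the image of $H_n(W)$. When one of its arguments lies in $K$, the form is the ordinary intersection pairing, up to our fixed sign, and so is $(-1)^n$-hermitian. By duality, $K^\perp$ is the kernel of $A_\rho\to H_n(W,\partial W)$, that is, the image of $H_n(F\times S^1,F)$. Since $\rho(z)=1$, all these classes are absolute, so $K^\perp\subset K$. In a basis adapted to $K^\perp\subset K\subset A_\rho$ the form is
$$
\begin{pmatrix}0&0&X\\0&\Lambda&Y\\(-1)^nX^*&(-1)^nY^*&\Xi\end{pmatrix},
$$
where $\Lambda$ is the nondegenerate part of the intersection form of $W$.

The determinant does not depend on $\Xi$. Setting $\Xi=0$ gives a $(-1)^n$-hermitian matrix with the same signature as $\Lambda$, and the argument of its determinant is determined by $r$ and this signature. By Novikov additivity and the index theorem \cite{AS}, the signature does not depend on $\rho$. It is $0$ for odd $n$, and $(-1)^{n/2}\sigma(M)$ for even $n$.

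Thus $\rho(g)=1$ for all $\rho$, and $g$ dies in $H_1(M)=H_1(W)/\langle z\rangle$. Now take $\rho$ trivial. For odd $n$ the matrix is real and skew-symmetric, so $\varepsilon=1$. For even $n$ we have $\varepsilon=1$ exactly when $r\equiv(-1)^{n/2}\sigma(M)\pmod4$. Here $r=\chi(M)-2\chi(F)$, and $\chi(F)$ is even because $\dim F\equiv2\pmod4$.
\end{proof}

The next lemma extracts an untwisted $Z$ from the twisted blocks of Lemma \ref{handles}. It is the main use of Theorem 3.

\begin{lemma}\label{untwist}
Suppose that $z$ has finite order in $H_1(F)$. Then the loops $\gamma_i$ of Lemma \ref{handles} can be chosen in a neighborhood of a graph so that
$$
Z_{\gamma_1}\nat\cdots\nat Z_{\gamma_k}\ =\ Z\nat L\nat E_\psi.
$$
Here $L$ is positive and $\Sigma(\psi)=0$, all three blocks are supported in that neighborhood with its handles added, and the support of $Z$ misses $F-\mathrm{int}\,O$.
\end{lemma}

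\begin{proof}
For some $d\ge2$, the element $\gamma^d$ is a product of $h$ commutators in $\pi_1F$. Embed a wedge of $2h+1$ circles, based in $O$, representing $\gamma$ and the entries of these commutators. Its regular neighborhood $U$ has free fundamental group on generators $x,v_i,w_i$. Choose loops in $U$ representing
$$
\gamma_1=\dots=\gamma_{d-1}=x,\qquad\gamma_d=x^{1-d}\,[v_1,w_1]\cdots[v_h,w_h],
$$
framed so that each is homotopic to $\gamma$ in $F$. By Lemma \ref{Zform}, the block $K=Z_{\gamma_1}\nat\cdots\nat Z_{\gamma_d}$ has $\delta=1$ over $\bz[\pi_1U]$, and its Seifert form is a $\Phi$ as in Theorem 3.

Let $a_i,b_i$ be the belt spheres of the $i$th summand. Let $K'$ be $K$ with the blocks $E_-(\id)$ of the first two summands omitted, so that $K$ is $K'$ surgered along $a_1$ and $a_2$. The sphere $b_1$ bounds a framed cocore disk in $K'$. Hence $a_2$ is isotopic in $K'$ to a framed connected sum $a_2\,\#\,b_1$, which we form without leaving the part of the fiber that replaces $O$. By general position the isotopy misses the other surgery sphere. The framed spheres $a_1$ and $a_2\,\#\,b_1$ meet once in the fiber, and so have a neighborhood $Q$. Therefore $K=Z\nat K'$, and $\delta(K')=1$.

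Add further copies of $K$ inside $U$, with supports disjoint from each other and from those already used. By Theorem 3, the sum of $K'$ with a suitable number of them has a triangular Seifert form. By Lemma \ref{thimble}(b) that sum is $L\nat E_\psi$, and $\Sigma(\psi)=0$ by (P3).
\end{proof}

\begin{proof}[Proof of Theorem 1]
Suppose that $\alpha(u)$ has infinite order, and take a taut fiber $F$. Some closed oriented surface has nonzero intersection number with $F$, so $z$ has finite order in $H_1(W)=H_1(F)$. By Lemmas \ref{handles} and \ref{delta}, after adding handles to $F$ we may assume that $\delta(W)=\pm1$.

Form $W^\circ$ for this $F$. If the sign is $+$, then $(W^\circ)^{(k)}$ is positive for some $k$, by Proposition \ref{stable}. If it is $-$, apply the proposition to $N'\nat W^\circ$ instead. Then some $(W^\circ)^{(k)}$ is Lefschetz with exactly one negative critical point.

Now carry out Lemma \ref{untwist} along $k+k_0$ disjoint graphs. By Lemma \ref{handles}, the class $u$ has a taut fiber $F'$ whose exterior is
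$$
W'\ =\ W^\circ\nat Z^{k+k_0}\nat L\nat E_\psi .
$$
Here $L$ is positive, and $\psi$ is a product of pseudo-isotopies with disjoint supports, so $\Sigma(\psi)=0$. By (P4) we may assume that $\psi$ is the identity over the supports of the last $k_0$ copies of $Z$, joined by arcs. Removing these from $F'$ does not change the fundamental group, so we still have $\Sigma(\psi)=0$. As $Z$ commutes with every block,
$$
W'\ =\ (W^\circ)^{(k)}\nat L\nat E_\psi^{(k_0)}.
$$
The last summand is positive by Proposition \ref{stable}. Note that $k_0$ had to be known before $\psi$ was constructed.

So the fibration of $\partial W'$ extends to a Lefschetz fibration of $W'$ over a disk. Together with the projection of $F'\times D^2$ this is a Lefschetz fibration $M\to S^2$. It lies in the class $u$ because it has the framed fiber $F'$. It has one negative critical point or none, according to the sign in Lemma \ref{delta}, and increasing $k$ by multiples of $q$ makes the number of critical points arbitrarily large.

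Conversely, a regular fiber of any Lefschetz fibration is taut, and $\delta(W)=1$ if all the critical points are positive. So ({\bf c}) is necessary when $n$ is even.

Finally, a Lefschetz fibration with $r$ critical points has $\chi(M)=2\chi(F)+(-1)^nr$. The Euler class of the tangents to the fibers extends over the critical points to a class in $H^{2n-2}(M)$, whose value on $[F]$ is $\chi(F)$. If $\alpha(u)$ has finite order, then so does $[F]$, and hence $\chi(F)=0$.
\end{proof}

\begin{example}
Let $M=C\times Y$, where $C$ is a closed surface of positive genus and $Y$ is any closed connected oriented manifold of dimension $2n-2$. Project to $C$ and follow with a map $C\to S^2$ of degree one. The composite is zero on $\pi_2$, so no map homotopic to it has a section. It is nevertheless homotopic to a Lefschetz fibration. All the critical points can be taken positive, since for even $n$ we have $\sigma(M)=0$, and both $\chi(C)$ and $\chi(Y)$ are even.

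On the other hand, for even $n$ the connected sum of two copies of $S^1\times S^{2n-1}$ has no Lefschetz fibration over $S^2$, because $b_2=0$ and $\chi=-2$. So the hypothesis on $\alpha(u)$ cannot be dropped.
\end{example}

\section{Construction of Lefschetz pencils}

\begin{proof}[Proof of Theorem 2]
Let $\mathcal L$ be a complex line bundle whose Chern class is the given class. Choose a section $(s_0,s_1)$ of $\mathcal L\oplus\mathcal L$ transverse to zero, with zero set $B$. Use it to identify a tubular neighborhood of $B$ with a disk bundle in $(\mathcal L\oplus\mathcal L)|_B$. The map $u=[s_0:s_1]$ has the required form on this neighborhood, and the closures of its regular fibers are dual to $c_1(\mathcal L)$.

Let $X$ be the exterior of $B$, and let $\widehat M$ be the blow-up of $M$ along $B$. Then $u$ is a fiber bundle on $\partial X$, and it extends as a fiber bundle over $\widehat M-\mathrm{int}\,X$. Since $B$ has codimension four,
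$$
H^2(X)=H^2(M)\qquad\text{and}\qquad\pi_1X=\pi_1M=\pi_1\widehat M .
$$

By changing the section in a small ball, we can add an unknotted $(2n-4)$-sphere to $B$. This changes $\widehat M$ by connected sum with an $S^{2n-2}$-bundle over $S^2$, and so adds $2$ to its Euler characteristic without changing its signature. After adding one or two such spheres, we may assume that $B\ne\emptyset$, and that $\widehat M$ satisfies ({\bf c}) if $n$ is even.

It remains to deform $u:X\to S^2$, relative to the boundary, to a Lefschetz fibration with positive critical points. The constructions of Section 1 take place in the interior of the fiber and apply unchanged to $X$. The meridian again has finite order in homology, as $c_1(\mathcal L)$ has infinite order in $H^2(X)$.

Closedness was used only in Lemma \ref{delta}. Let $W$ be the exterior of a taut fiber in $X$. The exterior of the corresponding closed fiber in $\widehat M$ is an extension of the block $W$, so the two have the same Seifert matrix after applying any character of $\pi_1X=\pi_1\widehat M$. The proof of Lemma \ref{delta}, applied to $\widehat M$, therefore gives $\delta(W)=+z^t$. The proof of Theorem 1 now produces the desired fibration.
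\end{proof}

\section{Proof of Theorem 3}

We first triangularize forms by adding copies of one fixed integral form $S$, and then show that a multiple of $\Phi$ is built from copies of $S$. Note that $\bh(T)$ changes by a congruence when $T$ is conjugated by a matrix with trivial torsion, and that $\bh(T)^{-1}$ is congruent to $\bh(T^{-1})$. Any integral form $\smat0XY0$ is congruent to $\bh(X(Y^*)^{-1})$.

\begin{lemma}\label{S}
There is a matrix $D\in GL_8(\bz)$ such that $S=\bh(D)$ is triangular and congruent to $S^{-1}$. Moreover there are integral row vectors $\xi,\eta$ with
$$
\xi S\eta^*=1,\qquad\xi S\xi^*=\eta S\xi^*=\eta S\eta^*=0,
$$
such that $S^{-1}+\xi^*r\eta$ is triangular for every $r\in R$.
\end{lemma}

\begin{proof}
Let $\theta=\smat1031$ and $A=\smat01{-1}3$. Then $A\theta A^*=\theta$ and $\det(A-I)=-1$. So the rows of $(I\ \,I)$ and $(I\ \,A)$ span complementary isotropic summands of $\theta\oplus(-\theta)$, which is therefore congruent to some $\bh(T_0)$. The form $-\theta$ has determinant $1$ and takes the value $1$ on $(1,-1)$, so it is triangular. Hence $\bh(T_0)$ is triangular.

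Put $T=\smat{T_0}0I{T_0}$ and $D=T\oplus T^{-1}$. After reordering the basis, $\bh(T)$ is block lower triangular with two diagonal blocks $\bh(T_0)$. So $S$ is triangular, and it is congruent to its inverse.

Let $\xi$ and $\eta$ be the basis vectors indexing the row and column of an entry $1$ in the off-diagonal block of $\bh(T)$. They satisfy the displayed equations. Adding $\xi^*r\eta$ to $S^{-1}$ changes only the off-diagonal block of $\bh(T)^{-1}$, so the result is still triangular.
\end{proof}

\begin{lemma}\label{elementary}
If $e$ is an elementary matrix, then $\Theta\oplus S^3$ is built from $\Theta e$ and a triangular form.
\end{lemma}

\begin{proof}
Let $x,y$ be column vectors with $y^*\Theta^{-1}x=0$, so that $\Theta+xy^*$ is invertible. Put $v=x\xi+y\eta$, and note that $vSv^*=xy^*$. The congruence $\smat Iv0I$ shows that $\Theta\oplus S$ is built from $\Theta+xy^*$ and a Schur complement $S'$ whose inverse is
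\begin{equation}
\Psi\ =\ S^{-1}+v^*\Theta^{-1}v\ =\ S^{-1}+\xi^*r_1\xi+\xi^*r_2\eta+\eta^*r_3\eta. \tag{{\bf x}}
\end{equation}
Here $r_1=x^*\Theta^{-1}x$, $r_2=x^*\Theta^{-1}y$ and $r_3=y^*\Theta^{-1}y$. In the special case where these three elements vanish, $S'=S$.

Let $w$ be the matrix with rows $\xi$ and $\eta$, and put $\nu=wSw^*=\smat0100$ and $\rho=\smat{r_1}{r_2}0{r_3}$. Then $\Psi Sw^*=w^*(I+\rho\nu)$, and so for all values of the $r_i$,
$$
w\Psi^{-1}w^*\ =\ \nu(I+\rho\nu)^{-1}\ =\ \nu .
$$
In particular $\xi\Psi^{-1}\xi^*=\eta\Psi^{-1}\eta^*=0$. We can therefore apply the special case to $\Psi$, with $(x,y)=(-\xi^*r_1,\xi^*)$, and then to the result with $(x,y)=(-\eta^*r_3,\eta^*)$. This shows that $\Psi\oplus S^2$ is built from $S^{-1}+\xi^*r_2\eta$ and two copies of $S$, and so is triangular. Inverting, $S'\oplus S^2$ is triangular.

Finally, write $e=I+\epsilon_ir\epsilon_j^*$, where $\epsilon_i\ne\epsilon_j$ are standard column vectors. Take $x=\Theta\epsilon_ir$ and $y=\epsilon_j$. Then $y^*\Theta^{-1}x=0$ and $\Theta+xy^*=\Theta e$.
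\end{proof}

\begin{lemma}\label{pivots}
For some $q>0$ depending only on $d$ and $h$, the form $\Phi^q$ is built from copies of $S$.
\end{lemma}

\begin{proof}
We work with right modules over the ring $\Lambda$ of $8\times8$ matrices over $R$. It contains $D$, which commutes with the scalar matrices $G$. The sum of eight copies of $C_i$ is the same $2\times2$ matrix, viewed over $\Lambda$.

Say that an invertible matrix $T$ over $\Lambda$ {\it reduces to $T'$ with pivot $c$} if it is conjugate to a matrix with upper left entry $c$ and Schur complement $T'$. All the changes of basis below are triangular up to order, with diagonal entries in the group generated by $-1$, $D$ and $G$. They have trivial torsion, and so $\bh(T)$ is then built from $\bh(c)$ and $\bh(T')$. It therefore suffices to reduce a multiple of $C_1\oplus\dots\oplus C_d$ completely, with all pivots equal to $D^{\pm1}$.

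For a monic polynomial $p\in\Lambda[\lambda]$, let $T_p$ be multiplication by $\lambda$ on $\Lambda[\lambda]/p\Lambda[\lambda]$. We call $p(0)$ its {\it constant}, and require it to be a unit. Thus $C_i=T_p$ for a quadratic $p$ with constant $g_i$. We write $x\lambda$ for $Tx$. There are three moves, in which the pivot $c$ is any prescribed unit.

(i) {\it If $p'$ is quadratic, then $T_p\oplus T_{p'}$ reduces to $T_{p''}$, where $p''=p\cdot(\lambda-c^{-1}p'(0))$.}

Let $e$ and $e'$ be the cyclic generators, and let $N=\deg p$. Use the basis
$$
e',\qquad f=e'(\lambda-c),\qquad\tilde e=e-e'c\,p(0)^{-1},\qquad e\lambda,\ \dots,\ e\lambda^{N-1}.
$$
The pivot at $e'$ is $c$. The Schur complement is obtained by applying $T$ to the other basis vectors and setting $e'\lambda=0$, that is, $e'=-fc^{-1}$. For this new operator one finds $\tilde e\,p(\lambda)=f$ and $f\lambda=fc^{-1}p'(0)$, as claimed.

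(ii) {\it If $\deg p=N\ge2$, then $T_p$ reduces to $T_{p'}$ for every monic $p'$ of degree $N-1$ with $p'(0)=-c^{-1}p(0)$.}

Write $p'=\lambda^{N-1}+\sum_{i=1}^{N-1}\lambda^{i-1}c_i$, and let $f_1,\dots,f_{N-1}$ be the standard cyclic basis for $T_{p'}$. Given $\beta_1,\dots,\beta_{N-1}\in\Lambda$, adjoin a vector $e$ and define
$$
Te=ec+f_1,\qquad Tf_i=T_{p'}f_i+(ec+f_1)\beta_i.
$$
This operator has pivot $c$ and Schur complement $T_{p'}$. Put $p_1=\lambda-c$ and $p_{i+1}=\lambda(p_i-\beta_i)$. Then $f_i=ep_i$, so $e$ is a cyclic vector, with polynomial $p_N+\sum_{i<N}p_ic_i$. The constant term of this polynomial is $-cc_1=p(0)$. For $0<i<N$, its coefficient of $\lambda^{N-i}$ is $-\beta_i$ plus terms that involve no $\beta_j$ with $j\ge i$. So the $\beta_i$ can be chosen in turn to make it equal to $p$.

(iii) {\it Let $w=g_1\cdots g_d$, let $N\ge3h+1$ be even, and let $\kappa$ be a unit. Then there are monic $p,p'$ of degree $N$, with constants $\kappa$ and $\kappa w^{-1}$, such that $T_p$ is conjugate to $T_{p'}$.}

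Given units $u_1,\dots,u_N$, consider the tridiagonal operator
$$
Tx_i=(x_{i-1}+x_{i+1})u_i^{-1}\quad(1\le i\le N),\qquad x_0=x_{N+1}=0.
$$
The recursion $x_{i+1}=x_i\lambda u_i-x_{i-1}$ shows that $x_1$ is a cyclic vector, killed by a polynomial with leading coefficient $u_1\cdots u_N$ and constant term $(-1)^{N/2}$. Its monic polynomial thus has constant $(-1)^{N/2}(u_1\cdots u_N)^{-1}$. In the same way $x_N$ is cyclic, with constant $(-1)^{N/2}(u_N\cdots u_1)^{-1}$.

Write $w=\prod_{i=1}^ha_ib_ia_i^{-1}b_i^{-1}$, put $y=(-1)^{N/2}\kappa^{-1}$, and take
$$
(u_1,\dots,u_N)\ =\ (a_1b_1,\,a_1^{-1},\,b_1^{-1},\ \dots,\ a_hb_h,\,a_h^{-1},\,b_h^{-1},\ 1,\dots,1,\ y).
$$
The product in this order is $wy$, and in the reverse order it is $y$. This proves (iii).

We now combine the moves. Take $j$ copies of $C_1\oplus\dots\oplus C_d$, and let the pivots alternate between $D$ and $D^{-1}$. Repeating the list $C_1,\dots,C_d$ three times if necessary, we may assume that $d\ge3$. By (i), the $dj$ summands merge into a single $T_p$ of size $dj+1$, whose constant is $w^j$ times $\pm$ a power of $D$.

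Next lower the size one step at a time by (ii). On reaching an even size $N\ge3h+1$, we may choose the new polynomial to be the $p$ of (iii), and then replace it by $p'$. This removes one factor $w$ from the constant. Since $d\ge3$, there are at least $j$ such sizes once $j$ is large in terms of $h$, and so we can remove exactly $j$ factors.

We arrive at size one after an odd number $2dj-1$ of pivots $c$, each of which has multiplied the constant by $-c^{-1}$. The remaining $1\times1$ matrix is minus its constant, which is $D^{\pm1}$. The lemma follows with $q=8j$, or $24j$ if the list was repeated.
\end{proof}

\begin{proof}[Proof of Theorem 3]
By Lemmas \ref{S} and \ref{pivots}, the form $\Phi^q$ is triangular. For any form $\Theta$, listing first one block $S$ from each copy of $\Phi^q$ shows that $\Theta\oplus\Phi^{kq}$ is built from $\Theta\oplus S^k$ and further copies of $S$. So it is triangular whenever $\Theta\oplus S^k$ is.

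If $\Theta$ is trivial in $K_1(R)$, then for large $k$ the matrix
$$
\Theta\oplus S^k\ =\ (I\oplus S^k)(\Theta\oplus I)
$$
is a triangular form times a product of elementary matrices. By repeated use of Lemma \ref{elementary}, it becomes triangular when more copies of $S$ are added. The last assertion of the theorem follows from one application of that lemma to $\Theta\oplus\Phi^{kq}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Akbulut and \c C. Karakurt, {\it Every $4$-manifold is BLF}, J. G\"okova Geom. Topol. {\bf 2} (2008).

\bibitem{AS} M. F. Atiyah and I. M. Singer, {\it The index of elliptic operators III}, Ann. of Math. {\bf 87} (1968).

\bibitem{Baykur} R. \.I. Baykur, {\it Existence of broken Lefschetz fibrations}, Int. Math. Res. Not. (2008).

\bibitem{Cerf} J. Cerf, {\it La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES {\bf 39} (1970).

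\bibitem{Co} P. M. Cohn, {\it Free rings and their relations}, 2nd ed., Academic Press, 1985.

\bibitem{Do} S. K. Donaldson, {\it Lefschetz pencils on symplectic manifolds}, J. Differential Geom. {\bf 53} (1999).

\bibitem{EF} J. B. Etnyre and T. Fuller, {\it Realizing $4$-manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006).

\bibitem{FP} L. Funar and C. Pintea, {\it Manifolds which admit maps with finitely many critical points into spheres of small dimensions}, arXiv:1611.04344.

\bibitem{GK} D. T. Gay and R. Kirby, {\it Indefinite Morse $2$-functions: broken fibrations and generalizations}, Geom. Topol. {\bf 19} (2015).

\bibitem{Go} R. E. Gompf, {\it Symplectic structures from Lefschetz pencils in high dimensions}, Geom. Topol. Monogr. {\bf 7} (2004).

\bibitem{HW} A. Hatcher and J. Wagoner, {\it Pseudo-isotopies of compact manifolds}, Ast\'erisque {\bf 6} (1973).

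\bibitem{Hudson} J. F. P. Hudson, {\it Concordance, isotopy, and diffeotopy}, Ann. of Math. {\bf 91} (1970).

\bibitem{Kas} A. Kas, {\it On the handlebody decomposition associated to a Lefschetz fibration}, Pacific J. Math. {\bf 89} (1980).

\bibitem{KMT} R. Kirby, P. Melvin and P. Teichner, {\it Cohomotopy sets of $4$-manifolds}, Geom. Topol. Monogr. {\bf 18} (2012).

\bibitem{KLMM} H. Konno, J. Lin, A. Mukherjee and J. Mu\~noz-Ech\'aniz, {\it Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg--Witten theory}, arXiv:2511.00601.

\bibitem{Lekili} Y. Lekili, {\it Wrinkled fibrations on near-symplectic manifolds}, Geom. Topol. {\bf 13} (2009).

\bibitem{NR} W. Neumann and L. Rudolph, {\it Unfoldings in knot theory}, Math. Ann. {\bf 278} (1987).

\bibitem{Q1} F. Quinn, {\it Almost canonical inverse images}, Comment. Math. Helv. {\bf 49} (1974).

\bibitem{Q2} F. Quinn, {\it Open book decompositions, and the bordism of automorphisms}, Topology {\bf 18} (1979).

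\bibitem{RS} C. Rourke and B. Sanderson, {\it The compression theorem I}, Geom. Topol. {\bf 5} (2001).

\bibitem{So} A. R. Sourour, {\it A factorization theorem for matrices}, Linear and Multilinear Algebra {\bf 19} (1986).

\bibitem{Wd} F. Waldhausen, {\it Algebraic $K$-theory of generalized free products}, Ann. of Math. {\bf 108} (1978).

\bibitem{Wall} C. T. C. Wall, {\it Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\bibitem{Wi} H. E. Winkelnkemper, {\it Manifolds as open books}, Bull. Amer. Math. Soc. {\bf 79} (1973).

\end{thebibliography}

\end{document}
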